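# Sharp growth thresholds for quasiconvex functionals of $(p,q)$-growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the exponent $\frac{np}{n-1}$ cannot be exceeded in the theory of quasiconvex functionals of $(p,q)$-growth, for any $n\ge2$ and any $1<p<\infty$. Above it, lower semicontinuity fails along smooth sequences, and minimizers of smooth, strongly quasiconvex functionals can be singular on sets of almost full measure. We also show that a small gap between $p$ and $q$ does not restore the standard theory. For every $p$, including $p>n$, a logarithmic gap suffices for a quasiconvex integrand to violate $W^{1,p}$-quasiconvexity. It also suffices for the Lavrentiev phenomenon and for minimizers with no higher gradient integrability. All examples rest on one rigidity estimate for an explicit polyconvex function.

## 1. Introduction

### 1.1. Aim and scope

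Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain and consider
$$\mathscr F[u;\Omega]:=\int_\Omega F(\nabla u)\,dx,\qquad u\colon\Omega\to\mathbb R^N .$$
The integrand is *quasiconvex* if
$$F(z)\,|\Omega|\le\int_\Omega F(z+\nabla\varphi)\,dx\qquad\text{for all } z\in\mathbb R^{N\times n},\ \varphi\in C_c^\infty(\Omega;\mathbb R^N),\tag{1.1}$$
and *polyconvex* if it is a convex function of the minors of $z$. With $\langle z\rangle:=(1+|z|^2)^{1/2}$ and $1<p\le q<\infty$, we use the following hypotheses.

- **(H1)** $|z|^p\le F(z)\le L(1+|z|^q)$ for all $z$.
- **(H2)** $F-\langle\cdot\rangle^p$ is quasiconvex.
- **(H3)** $F\in C^\infty(\mathbb R^{N\times n})$.

For $p=q$ the picture is classical. The functional is weakly lower semicontinuous on $W^{1,p}$ [2]. Minimizers belong to $W^{1,s}_{\rm loc}$ for some $s>p$ [19], and they are smooth outside a closed null set [14, 3]. If $F''$ has natural growth and $p\ge2$, De Filippis, Kristensen, Mingione and Strong [11] have recently shown that this set has dimension less than $n$.

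The case $p<q$ goes back to Marcellini [23, 24]. Fonseca and Malý [15] proved lower semicontinuity along sequences of $W^{1,q}$-maps converging weakly in $W^{1,p}$ to a $W^{1,q}$-map, provided
$$q<\frac{np}{n-1}.\tag{1.2}$$
After the work of Schmidt [25], Gmeineder and Kristensen [20] obtained partial regularity of relaxed minimizers under (1.2) and $q<p+1$. This leaves two basic questions.

1. *Is (1.2) necessary?* The exponent comes from extending $W^{1,p}$-functions off spheres. The evidence for its optimality, due to Malý [22] and Acerbi and Dal Maso [1], is built on the determinant and confined to $p\le n-1$. For larger $p$, curves have positive capacity and these constructions break down.
2. *Is relaxation needed when $q$ is close to $p$?* For strongly convex integrands it is not, since minimizers then lie in $W^{1,q}_{\rm loc}$ [12, 9]. Ball and Murat [6] showed that (1.1) can fail for $\varphi\in W_0^{1,p}$, but their finite-valued example relies on cavitation [5] and needs $p<n\le q$.

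We give counterexamples on both counts, for all $n\ge2$ and $p>1$.

### 1.2. Relaxed functionals and notions of minimality

Besides $\mathscr F$ itself, we consider the relaxation used in [15, 25]:
$$\mathscr F_{\rm loc}[u;\Omega]:=\inf\Big\{\liminf_{j\to\infty}\mathscr F[u_j;\Omega]\colon\ u_j\in W^{1,q}_{\rm loc}\cap W^{1,p},\ u_j\rightharpoonup u\text{ in }W^{1,p}\Big\}.$$
The relaxation in [20] prescribes traces in $W^{1-1/q,q}$. Under (1.2) and (H1)–(H3) it has the same local minimizers [20, Section 6.3]. Beyond (1.2), Sobolev maps need not have such traces on any small sphere, so we work with $\mathscr F_{\rm loc}$. Minimizers are always taken in a Dirichlet class $u_0+W^{1,p}_0$.

## 2. Main results

**Theorem 2.1 (Above the threshold).** *Let $n\ge2$, $1<p<\infty$, $q>\frac{np}{n-1}$ and $\Omega=(0,1)^n$.*

*(a) There are $N$, a continuous integrand $F$ with (H1) and (H2), and maps $v_j\in C^\infty(\mathbb R^n;\mathbb R^N)$ such that $v_j\rightharpoonup0$ in $W^{1,p}(\Omega;\mathbb R^N)$ and*
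$$\limsup_{j\to\infty}\mathscr F[v_j;\Omega]<\mathscr F[0;\Omega].$$

*(b) Let $N=128(n+n^2)$ and $\varepsilon>0$. There are an integrand $F$ with (H1)–(H3), polyconvex if $p\ge2$, a map $u_0\in W^{1,p}(\Omega;\mathbb R^N)$ and a set $E\subset\Omega$ with $|E|\ge1-\varepsilon$ such that the following holds. Both $\mathscr F$ and $\mathscr F_{\rm loc}$ attain a finite minimum on $u_0+W_0^{1,p}$. No map in this class for which either functional is finite is Lipschitz in a neighbourhood of any point of $E$.*

**Theorem 2.2 (Arbitrarily small gaps).** *Let $n\ge2$, $1<p<\infty$, and let $\Omega$ be a ball. There are $N$, $D$ and integrands $F_1,F_2$ which satisfy (H2), (H3) and*
$$|z|^p\le F_i(z)\le L(1+|z|^p)\log^D(2+|z|),\tag{2.1}$$
*hence (H1) for every $q>p$, and which have the following properties.*

*(a) There is $\varphi\in W_0^{1,p}(\Omega;\mathbb R^N)$ with $\int_\Omega F_1(\nabla\varphi)\,dx<F_1(0)|\Omega|$. Thus $F_1$ is quasiconvex but not $W^{1,p}$-quasiconvex.*

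*(b) The functional $\mathscr F$ with integrand $F_2$ is weakly lower semicontinuous on $W^{1,p}$, and $F_2$ is polyconvex if $p>2$. For some quadratic polynomial $u_0$,*
$$\min_{v\in u_0+W_0^{1,p}}\mathscr F[v;\Omega]<\inf\Big\{\mathscr F[v;\Omega]\colon v\in u_0+W_0^{1,p},\ v\in W^{1,s}_{\rm loc}(\Omega)\text{ for some }s>p\Big\}.$$
*In particular, no minimizer belongs to $W^{1,s}_{\rm loc}$ for any $s>p$.*

Part (a) has a consequence for existence. Filling $\Omega$ with small copies of any test map shows that the infimum of $\int_\Omega F_1(\nabla u)+|u|^p\,dx$ on $W_0^{1,p}$ equals that of $\int_\Omega F_1(\nabla u)\,dx$. A minimizer would have to vanish, which (a) excludes. So quasiconvexity and coercivity do not give existence for finite-valued integrands, however large $p$ is.

### 2.1. Comparison with earlier work

Theorem 2.1(a) shows that the theorem of Fonseca and Malý is optimal, up to the endpoint, for every $n$ and $p$. Theorem 2.1(b) does the same for [20, Theorem 2.2] when $p\le n-1$. For $p>n-1$ it gives, to our knowledge, the first upper bound on the admissible $q$. The classical convex counterexamples to regularity [18, 24] require $p<n-1$.

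The Lavrentiev phenomenon is known for $x$-dependent convex integrands [13, 4] and for elastic energies taking the value $+\infty$ [16, 7]. In Theorem 2.2 the integrand is autonomous, finite and smooth, and the gap is logarithmic.

We note what is *not* proved. The number $N$ of components is large. The datum in Theorem 2.1(b) is rough, and the regularity range $p+1\le q\le\frac{np}{n-1}$ is not addressed. Theorem 2.2(b) concerns minimizers of $\mathscr F$; we do not settle higher integrability for relaxed minimizers.

### 2.2. Main points and novelties

As in [27, 21], the integrand is built around a prescribed map. Exposing each point of the gradient range by a polyaffine function is an idea that also appears in the recent work of Guerra and Tione [21].

The new ingredient is quantitative unique continuation. We construct a compactly supported map $g$ whose gradient records the position $x$, and a polyconvex function vanishing on the gradient of $(g,h)$, where $h$ is an essentially arbitrary second map. If a competitor resembles $g$ on a small ball, it must reproduce $(g,h)$ on a larger ball, with an error *linear* in its energy. Taking for $h$ another copy of $g$, the estimate can be iterated.

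- If $h$ is a translate of $g$, we obtain a **tube**. At gradient size $\Lambda$ and width $\varepsilon$, it costs $\Lambda^p\varepsilon^{n-1}$ per unit length, while ending it costs $\Lambda^q\varepsilon^n$. The first can be small and the second large exactly when $q>\frac{np}{n-1}$.
- If $h$ is a smaller and steeper copy of $g$, we obtain a **cascade**, which ends in a point singularity.

Cascades replace Ball's cavities, and tubes replace the thin channels in Malý's example. Neither relies on topology or capacity, so there is no restriction on $p$.

### 2.3. Structure of the paper

Section 3 collects standard tools. The rigidity estimate is proved in Section 4 and iterated in Section 5. Section 6 derives the inequalities that give lower bounds for quasiconvex envelopes. The theorems are proved in Section 7.

## 3. Preliminaries

We write $B_r=B(0,r)$, and $M$ for the uncentred maximal operator. For $s\ne0$, possibly negative, we put $v_{x,s}(y):=s^{-1}v(x+sy)$. For $r\le1$ we use the weak distance
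$$d_r(v,w):=\sup\Big\{\int_{B_r}\langle\nabla v-\nabla w,\zeta\rangle\,dx\colon\ \zeta\in C^1_c(B_r),\ |\nabla\zeta|\le1\Big\}.$$
It is bounded by $C\|v-w\|_{L^1}$ and by $\|\nabla v-\nabla w\|_{L^1}$.

The following facts can be found in [10].

- **(Q1)** If $f$ is continuous and bounded below, then $f^{\rm qc}(z):=\inf_{\varphi\in C_c^\infty(B_1)}|B_1|^{-1}\int_{B_1} f(z+\nabla\varphi)\,dx$ is the largest quasiconvex function below $f$. If $f$ has linear growth and $v\in W^{1,1}(B_1)$, there are $v_j\to v$ in $L^1$ with $\int f(\nabla v_j)\to\int f^{\rm qc}(\nabla v)$.
- **(Q2)** Quasiconvex functions are separately convex, hence subharmonic. Let $f_\delta$ be the convolution with a radial mollifier at scale $\delta$. Then $f_\delta\ge f$, and $f_\delta$ inherits quasiconvexity and polyconvexity. If $|f|\le C\langle\cdot\rangle^{p+1}$, then $f_\delta-f\le C\delta\langle\cdot\rangle^p$.
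- **(Q3)** Integrals of non-negative quasiconvex functions of growth at most $p$ are weakly lower semicontinuous on $W^{1,p}$. The same then holds for countable sums of such integrals.

We also use Lipschitz truncation [17, Proposition A.1]. For $v\in W^{1,1}(B_1)$ and $R\ge1$ there is $\tilde v$ with $|\nabla\tilde v|\le CR$ and
$$|\{\tilde v\neq v\}|+\|\nabla v-\nabla\tilde v\|_{L^1}\le C\int_{B_1}(|\nabla v|-R)_+\,dx.\tag{3.1}$$

**Lemma 3.1** ([26]; see also [8]). *Let $\mathbb A$ be a homogeneous first order operator with constant coefficients whose symbol is injective at every non-zero complex frequency. Then $\ker\mathbb A$ is finite dimensional, and on a ball, for $1<s<\infty$,*
$$\inf_{k\in\ker\mathbb A}\|v-k\|_{L^1}\le C\|\mathbb Av\|_{L^1},\qquad\inf_{k\in\ker\mathbb A}\|v-k\|_{W^{1,s}}\le C\|\mathbb Av\|_{L^s}.$$

## 4. A rigid polyconvex penalisation

Constants in this section depend only on $n$.

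### 4.1. The model map

Let $\psi\colon[0,\infty)\to[0,1]$ be smooth and non-decreasing, with $\psi=0$ on $[0,2]$, $\psi=1$ on $[6,\infty)$, and $\psi(t)=e^{-1/(t-2)}$ for $t$ slightly larger than $2$. Let $\chi\in C_c^\infty(B_5)$ equal $1$ on $B_4$. With $N_0:=n+n^2$, define $g=(g^{\rm p},g^{\rm c})\colon\mathbb R^n\to\mathbb R^{N_0}$ by
$$g^{\rm p}(x):=(1-\psi(|x|))\,x,\qquad g^{\rm c}(x):=\chi(x)\,x\otimes x .$$
It is supported in $\overline B_6$.

Write $z=(z^{\rm p},z^{\rm c})\in\mathbb R^{N_0\times n}$. The entries of $z^{\rm c}$ are denoted $z^{ij}_k$, where $k$ is the index of differentiation. Put
$$\xi(z)_i:=\tfrac12z^{ii}_i,\qquad(\mathsf Ly)^{ij}_k:=\delta_{ik}y_j+\delta_{jk}y_i,\qquad\mathfrak n(z):=\big|\big(z^{\rm p}-I,\ z^{\rm c}-\mathsf L\xi(z)\big)\big| .$$
On $B_2$ we have $\nabla g(x)=(I,\mathsf Lx)$, so $\xi(\nabla g(x))=x$ and $\mathfrak n(\nabla g)=0$.

Fix $j(i)\ne i$ for each $i$, and let $\sigma_2$ be the sum of the principal $2\times2$ minors. For a large constant $K$, define the null Lagrangian
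$$\omega(z):=K\sigma_2(z^{\rm p})+\tfrac12\sum_i\big(z^{ii}_iz^{ij(i)}_{j(i)}-z^{ii}_{j(i)}z^{ij(i)}_i\big).$$

**Lemma 4.1.** *(a) If $K$ is large, then $\omega(\nabla g(x)-\nabla g(y))\ge\min\{|x-y|^2,1\}$ for all $x\in\mathbb R^n$ and $|y|\le\frac32$.*

*(b) The operator $\mathbb Av:=\nabla v-\mathsf L\xi(\nabla v)$, acting on $\mathbb R^{n\times n}$-valued maps, satisfies the hypothesis of Lemma 3.1. Its kernel consists of the maps with $\nabla v=\mathsf L(\lambda x+\mu)$, where $\lambda\in\mathbb R$ and $\mu\in\mathbb R^n$.*

*Proof.* Ad (a). With $\hat x=x/|x|$ we have
$$I-\nabla g^{\rm p}(x)=\psi I+|x|\psi'\,\hat x\otimes\hat x,\tag{4.1}$$
and $\sigma_2$ of this matrix is at least $\psi^2$. The second part of $\omega$ takes the value $|y|^2$ at $\mathsf Ly$. This gives the claim for $|x|\le4$. For $|x|>4$ the left-hand side is at least $K\psi(4)^2-C$.

Ad (b). Suppose $a^{ij}\zeta_k=(\mathsf Ly)^{ij}_k$ with complex $a,\zeta,y$, and $y_i\ne0$. The components $ii$ force $\zeta_j=0$ for $j\neq i$. This contradicts $a^{ij}\zeta_j=y_i$. Hence $y=0$, which proves injectivity. If $\nabla v=\mathsf Ly(x)$, the components $ii$ show that $y_i$ depends only on $x_i$. The components $ij$ then give $y_i'=y_j'$ for $i\neq j$. ∎

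### 4.2. The penalisation

Put $H:=128\|g\|_{C^3}$. Let $h$ be any smooth map on $\mathbb R^n$ with at most $128N_0$ components and
$$|\nabla h|,\ |\nabla^2h|,\ |\nabla^3h|\le H.\tag{4.2}$$
Let $G:=(g,h)$, and split matrices and maps accordingly as $z=(z',z'')$ and $v=(v',v'')$. The quantities $\xi,\mathfrak n,z^{\rm p}$ refer to $z'$. For $|y|\le\frac32$ put
$$T_y(z):=z-\nabla G(y)-\nabla^2G(y)(\xi(z)-y).$$
The first block of $T_y(z)$ has norm $\mathfrak n(z)$. We define
$$\begin{aligned}P(z):={}&\sup_{|y|\le3/2}\Big(c_0|z-\nabla G(y)|^2+c_0|T_y(z)|-\omega(z'-\nabla g(y))\Big)_+\\&+\sup_{|\tau|=1}\Big(\mathfrak n(z)-\frac{c_1}{a}(1-\tau\cdot z^{\rm p}\tau)-C_1a^{2n}\Big)_++(|z|-R)_+ .\end{aligned}\tag{4.3}$$
This function is polyconvex and locally Lipschitz, and it has quadratic growth.

**Lemma 4.2.** *There are $c_0,c_2>0$ and $R\geq1$ with the following property. For every $c_1>0$ there is $C_1$ such that, for all small $a>0$,*
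$$P=0\quad\text{on }\nabla G(\mathbb R^n)\text{ and on }\{|z'|\le c_2,\ |z''|\le H\}.\tag{4.4}$$

*Proof.* The sets in (4.4) are bounded, which fixes $R$. By Taylor's theorem for $|x|\le2$, and by boundedness otherwise,
$$|\nabla G(x)-\nabla G(y)|^2+|T_y(\nabla G(x))|\le C\min\{|x-y|^2,1\}.$$
Lemma 4.1(a), applied with $|x|\geq6$, also gives $\omega(z'-\nabla g(y))\ge\frac12$ for small $z'$. So the first term in (4.3) vanishes on both sets if $c_0$ is small.

At $z=\nabla G(x)$, formula (4.1) gives $1-\tau\cdot z^{\rm p}\tau\ge\psi$. The flatness of $\psi$ at $2$ gives $\mathfrak n(z)\le C\psi^{2n/(2n+1)}$. By Young's inequality this is at most $c_1\psi/a+C_1a^{2n}$. For small $z'$ we have $1-\tau\cdot z^{\rm p}\tau\ge\frac12$, and it suffices to take $a$ small. ∎

The constants $c_1$ and $a$ are fixed in the next proof. We also need versions of $P$ with linear growth. Put $\tilde P:=\min\{P,1+|\cdot|\}$, and let
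$$Q\in\{P,\ \tilde P,\ \tilde P^{\rm qc}\}.$$
Each choice satisfies (4.4) and $(|z|-R)_+\le Q\le C\langle z\rangle^\kappa$, where $\kappa=2$ for $Q=P$ and $\kappa=1$ otherwise.

### 4.3. The rigidity estimate

For $Y(x)=\lambda x+\mu$, let $G_Y=(g_Y,h_Y)$ denote a map with $\nabla G_Y=(\nabla G)\circ Y$. We measure $Y$ by $|Y|:=|\lambda|+|\mu|$.

**Proposition 4.3.** *There are $\eta>0$ and $C$ with the following property. Let $v\in W^{1,1}(B_1)$, let $Y_0=\mathrm{id}$ or $Y_0=0$, and assume*
$$d:=d_{1/8}(v',g_{Y_0})\le\eta,\qquad\pi:=\int_{B_1}Q(\nabla v)\,dx\le\eta .$$
*Then there is $Y$ with $|Y-Y_0|\le C(d+\pi)$ and*
$$d_{3/4}(v,G_Y)\le C\pi.\tag{4.5}$$
*If $Q=P$ or $Q=\tilde P$, then moreover*
$$\int_{B_{3/4}}\min\big\{|\nabla v-\nabla G_Y|,\,|\nabla v-\nabla G_Y|^2\big\}\,dx\le C\pi.\tag{4.6}$$

*Proof.* *Step 1. Reduction to Lipschitz maps.* The case $Q=\tilde P^{\rm qc}$ follows from the case $Q=\tilde P$ by (Q1), because $d_r$ is continuous in $L^1$. Since $\tilde P\le P$, it suffices to treat $\tilde P$. The truncation (3.1) changes $\nabla v$ by at most $C\pi$ in $L^1$, and it satisfies $\int P(\nabla\tilde v)\le C\pi$. So we may assume $|\nabla v|\le CR$ and $Q=P$. The constants in Steps 2 and 3 do not depend on $c_1$, $C_1$ or $a$.

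*Step 2. Choice of $Y$.* Fix a radial function $0\le\zeta_0\in C_c^\infty(B_{1/16})$, not identically zero. Define $Y$ by
$$\int\zeta_0\,(\xi(\nabla v)-Y)\,dx=0,\qquad\int\zeta_0\,x\cdot(\xi(\nabla v)-Y)\,dx=0 .$$
Then $|Y-Y_0|\le Cd$, so $Y(B_1)\subset B_{3/2}$ for small $\eta$. Let $\phi:=v'-g_Y$, with the additive constant fixed by $\int\zeta_0\phi=0$. Put
$$\mathcal N(r):=\int_{B_r}\mathfrak n(\nabla v)\,dx .$$
The normalising conditions are continuous on $L^1$ and single out one element of the kernel in Lemma 4.1(b). We apply Lemma 3.1 with $s=\frac{2n}{n+1}$, the inequalities of Poincaré and Sobolev, and the boundedness of $\mathfrak n(\nabla v)$. For $\frac1{16}\le r\le1$ this gives
$$\|\phi\|_{L^1(B_r)}+\|\phi^{\rm p}\|_{W^{1,1}(B_r)}\le C\mathcal N(r),\qquad\|\phi\|^2_{L^2(B_r)}\le C\mathcal N(r)^{1+1/n}.\tag{4.7}$$

*Step 3. Improvement in the interior.* Taking $y=Y(x)$ in (4.3), we obtain
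$$c_0|\nabla v-\nabla G_Y|^2+c_0|T_Y(\nabla v)|\le\omega(\nabla\phi)+P(\nabla v).$$
Multiply by the square of a cut-off function $\zeta$, use $\int\omega(\nabla(\zeta\phi))=0$, and absorb. For $r<r'\le1$ we find
$$\int_{B_r}|\nabla v-\nabla G_Y|^2+|T_Y(\nabla v)|\,dx\le\frac{C}{(r'-r)^2}\|\phi\|_{L^2(B_{r'})}^2+C\pi.\tag{4.8}$$
The left-hand side dominates $\mathcal N(r)$. We claim that there are $\epsilon_*>0$ and $C_*$ such that, for $\frac1{16}\le r\le1-a$,
$$\mathcal N(r+a)\le\epsilon_*a^{2n}\quad\Longrightarrow\quad\mathcal N(r+\tfrac a2)\le C_*\pi.\tag{4.9}$$

To see this, put $\mathcal N_j:=\mathcal N(r+\frac a2+2^{-j-1}a)$. By (4.7) and (4.8),
$$\mathcal N_{j+1}\le C_34^ja^{-2}\mathcal N_j^{1+1/n}+C_3\pi .$$
Let $b_j:=\epsilon_*a^{2n}4^{-nj}$, where $2C_3\epsilon_*^{1/n}=4^{-n}$. If $\mathcal N_j\le b_j$, then $\mathcal N_{j+1}\le\frac12b_{j+1}+C_3\pi$. Hence $\mathcal N_j\le b_j$ persists until $2C_3\pi>b_{j+1}$ for the first time, and at that point $\mathcal N_{j+1}\le2C_3\pi$. If this never happens, then $\mathcal N_j\to0$. This proves (4.9).

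*Step 4. Extension.* On the sphere $S_t=\partial B_t$, with outer normal $\nu$, the tangential divergence theorem gives
$$\int_{S_t}\operatorname{div}_T\phi^{\rm p}=\frac{n-1}t\int_{S_t}\phi^{\rm p}\cdot\nu .$$
The sum of $1-\tau\cdot\nabla v^{\rm p}\tau$ over an orthonormal tangent frame equals $-\operatorname{div}_T\phi^{\rm p}$. We use the second term of (4.3), then the trace inequality and (4.7). For almost every $t\in(r,r+a)$ this yields
$$\int_{S_t}\mathfrak n(\nabla v)\le\frac{Cc_1}{a}\,\mathcal N(r+a)+CC_1a^{2n}+\int_{S_t}P(\nabla v).$$
Integrate in $t$, and fix $c_1$ so small that the first term can be absorbed:
$$\mathcal N(r+a)\le2\mathcal N(r)+2\pi+CC_1a^{2n+1}.$$
Now fix $a\le\frac1{16}$ such that Lemma 4.2 applies and $CC_1a\le\frac12\epsilon_*$. By (4.9),
$$\mathcal N(r)+\pi\le\tfrac14\epsilon_*a^{2n}\quad\Longrightarrow\quad\mathcal N(r+\tfrac a2)\le C_*\pi.\tag{4.10}$$

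*Step 5. Conclusion.* By the Arzelà–Ascoli theorem, $\|\phi\|_{L^2(B_{1/8})}$ is as small as we please if $\eta$ is small. By (4.8), so is $\mathcal N(\frac1{16})$. Finitely many applications of (4.10) give $\mathcal N(\frac78)\le C_*\pi$. Now (4.7) and (4.8) yield
$$\|\phi\|_{L^1(B_{3/4})}+\int_{B_{3/4}}|\nabla v-\nabla G_Y|^2+|T_Y(\nabla v)|\,dx\le C\pi,$$
which gives (4.6). Finally,
$$\nabla v-\nabla G_Y=T_Y(\nabla v)+\nabla^2G(Y)\,\xi(\nabla\phi).$$
Test with $\zeta$ and integrate the last term by parts, using (4.2). This gives (4.5). ∎

## 5. Tubes and cascades

For a map $w$ with $N_0$ components, we call $(x,s)$ a *chart* with *defect* $d_{1/8}(w_{x,s},g)$. Since $\nabla g^{\rm p}=I$ on $B_2$, a chart with small defect satisfies
$$\int_{B(x,|s|)}|\nabla w|\,dx\ge c|s|^n.\tag{5.1}$$
Our maps will consist of $m$ blocks $v^i$ with $N_0$ components each. Blocks are indexed modulo $m$, and $w\,\mathbf e_i$ is the map with $w$ in block $i$ and zero elsewhere.

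### 5.1. Tubes

Let $m=128$, and let $Q$ be associated with $h=g(\cdot-e_n/8)$. Put
$$U:=\sum_{i\in\mathbb Z}g(\cdot-ie_n/8)\,\mathbf e_i,\qquad U^+:=\sum_{i\ge0}g(\cdot-ie_n/8)\,\mathbf e_i,\qquad\mathcal Q(z):=\sum_{i=0}^{127}Q(z^i,z^{i+1}).$$
Copies of $g$ in the same block have centres at least $16$ apart. Hence (4.4) gives $\mathcal Q(\nabla U)=\mathcal Q(\nabla U^+)=0$. Also, $\mathcal Q$ vanishes near the origin.

**Lemma 5.1.** *There are $\epsilon_0>0$ and $C$ with the following property. Let $v\in W^{1,1}_{\rm loc}(\mathbb R^n)$ and $0<\epsilon\le\epsilon_0$, and let $(x_0,s_0)$ be a chart for $v^0$ with defect at most $\epsilon$. Then there is a chain $(x_i,s_i)$, ending at an index $l\le\infty$, such that with $\pi_i:=\int_{B_1}\mathcal Q(\nabla v_{x_i,s_i})$:*

*(a) $\sum_{i<l}\pi_i\le\epsilon$, and $\sum_{i\le l}\pi_i>\epsilon$ if $l<\infty$;*

*(b) each $(x_i,s_i)$ is a chart for $v^i$ with defect at most $C\epsilon$;*

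*(c) $\displaystyle\sum_{i<l}\Big(\Big|\frac{s_{i+1}}{s_i}-1\Big|+\Big|\frac{x_{i+1}-x_i}{s_i}-\frac{e_n}8\Big|\Big)\le C\epsilon$;*

*(d) if $Q=\tilde P$ and $i<l$, then $\int_{B_{3/4}}|\xi(\nabla v^i_{x_i,s_i})(y)-y|\,dy\le C\sqrt\epsilon$.*

*Proof.* Suppose $(x_i,s_i)$ has been found, with defect $\delta_i$, and $\pi_0+\dots+\pi_i\le\epsilon$. Apply Proposition 4.3 to $(v^i,v^{i+1})_{x_i,s_i}$ with $Y_0=\mathrm{id}$. Put
$$x_{i+1}:=x_i+s_iY^{-1}(e_n/8),\qquad s_{i+1}:=s_i/\lambda .$$
By (4.5), $\delta_{i+1}\le C\pi_i$. The $i$-th term in (c) is at most $C(\delta_i+\pi_i)$, and (d) follows from (4.6). ∎

By (c) we may assume that $\frac12\le s_i/s_0\le2$, that $x_i$ stays within $|s_0|$ of the line $x_0+\mathbb Re_n$, and that the balls $B(x_i,|s_i|)$ have bounded overlap. The linear dependence on $\pi$ in (4.5) is what makes this independent of the length of the chain.

### 5.2. Cascades

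Fix an exponent $t>\kappa$, and put $D_0:=5+t(n+3)/n$. Choose $m$ with
$$m\ge D_0+4,\qquad m(t-\kappa)\ge D_0+3 .$$
For a large integer $k_0$ and $k\ge k_0$, define $\Lambda_k,r_k,\rho_k$ by
$$\Lambda_k:=\frac{k!}{k_0!},\qquad r_k^n\Lambda_k^t=\frac{k_0^2}{k^2},\qquad\rho_k:=\frac{r_{k+1}}{r_k}\sim k^{-t/n}.$$
Let $Q_k$ be associated with $h_k:=\rho_k^3\,g(\cdot/\rho_k)$, which satisfies (4.2). Put
$$u_*:=\sum_{k\ge k_0}\Lambda_kr_k\,g(\cdot/r_k)\,\mathbf e_k,\qquad\mathcal P:=\sum_{k\ge k_0}\mathcal P_k,\qquad\mathcal P_k(z):=\frac{k^{D_0}}{r_k^n}\,Q_k\Big(\frac{z^k}{\Lambda_k},\frac{\rho_k^2z^{k+1}}{\Lambda_{k+1}}\Big).$$
Then $u_*\in W_0^{1,t}(B_6)$, with $\int|\nabla u_*|^t\le Ck_0$.

By (4.4), $\mathcal P_k(z)=0$ for $|z|\le c\Lambda_k$. For all $z$ we have $\mathcal P_k(z)\le Ck^{D_0+2}\Lambda_k^{t-\kappa}|z|^\kappa$. So the sum is locally finite, and
$$\mathcal P(z)\le C(k_0)(1+|z|^t)\log^{D_0+2}(2+|z|).\tag{5.2}$$

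**Lemma 5.2.** *For large $k_0$ we have $\int\mathcal P(\nabla u_*)\le1/k_0$. The partial sum $u_*^{(j)}$ over $k\le j$ satisfies*
$$\int(\mathcal P-\mathcal P_j)(\nabla u_*^{(j)})\,dx\le\frac1{k_0},\qquad\mathcal P_j(\nabla u_*^{(j)})\le Cj^{D_0}r_j^{-n}\mathbf 1_{B_{6r_j}}.$$

*Proof.* In the variable $y=x/r_k$, the argument of $Q_k$ is $\nabla(g,h_k)(y)$, where $Q_k$ vanishes, plus contributions from the other levels in blocks $k$ and $k+1$.

The lower levels contribute $O(k^{1-m})$. By (4.4), this matters only for $|y|\le6$. A higher level $i\ge k+m$ contributes $O(\Lambda_i/\Lambda_k)$, on a set of measure at most $C(\Lambda_i/\Lambda_k)^{-t}$. Therefore
$$\int\mathcal P_k(\nabla u_*)\,dx\le Ck^{D_0}\big(k^{1-m}+k^{-m(t-\kappa)}\big)\le Ck^{-3}.$$
For $u_*^{(j)}$ the same bound holds when $k<j$. For $k=j$ the argument of $Q_j$ is bounded, and it lies in the zero set (4.4) outside $B_{6r_j}$. For $k>j$ it lies in that set everywhere. ∎

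**Lemma 5.3.** *Fix $\theta\in(0,1)$, and let $k_0$ be large. Let $v\in W^{1,1}(B_1)$ satisfy $\int_{B_1}\mathcal P(\nabla v)\le k_0^2$. Suppose that (4.5) holds for the pair $(v^{k_0},\rho_{k_0}^2v^{k_0+1}/\Lambda_{k_0+1})$, with $\theta\le|\lambda|\le2$ and $|Y^{-1}(0)|\le\frac12$. Then there is a point within $Cr_{k_0+1}$ of $Y^{-1}(0)$ near which $v\notin W^{1,s}$ for any $s>t$.*

*Proof.* We construct charts $(x_k,s_kr_k)$ for $v^k/\Lambda_k$, starting from $(x_{k_0},s_{k_0})=(0,1)$. Let $\pi_k$ be the integral of $Q_k$ over $B_1$ for the correspondingly rescaled pair. As long as $|s_k|\ge\frac14$, we have $\pi_k\le Ck^{2-D_0}$.

Suppose (4.5) holds at level $k$, with the map $Y$. Put
$$x_{k+1}:=x_k+s_kr_kY^{-1}(0),\qquad s_{k+1}:=s_k/\lambda .$$
The new ball lies inside the old one. Rescaling (4.5), we see that the new chart has defect
$$\delta_{k+1}\le C\rho_k^{-n-3}\pi_k\le Ck^{-3}.$$
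So Proposition 4.3 applies at level $k+1$, with $Y_0=\mathrm{id}$, and gives $|Y-\mathrm{id}|\le Ck^{-3}$. These errors are summable. Hence $\frac14\le|s_k|\le2/\theta$ for all $k$, and the construction never stops.

The balls shrink to a point. By (5.1), the integral of $|\nabla v|^s$ over the $k$-th ball is at least $c\Lambda_k^sr_k^n\ge c\Lambda_k^{s-t}k^{-2}$, which tends to infinity. ∎

## 6. Two integral inequalities

In this section $Q=\tilde P$. Put $A:=\nabla g(0)$. We show that a smooth, compactly supported map must pay for having its gradient near $A$.

**Lemma 6.1.** *There are $\delta_1,\theta,c,C>0$, depending only on $n$, with the following property. Let $\varphi=(\varphi',\varphi'')\in C_c^\infty(\mathbb R^n)$. Then $\mathcal E:=\{|\nabla\varphi'-A|<\delta_1\}$ is covered by balls $B(x,r/4)$ with overlap at most $C$, such that*
$$B(x,r)\subset\{M|\nabla\varphi'|>c\}.$$
*With $\pi:=\int_{B_1}\tilde P(\nabla\varphi_{x,r})$, each ball is of one of two types:*

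*(I) $|\mathcal E\cap B(x,r/4)|\le Cr^n\min\{1,\pi\}$;*

*(II) $\varphi_{x,r}$ satisfies (4.5), with $\theta\le|\lambda|\le1$ and $|Y^{-1}(0)|\le\frac12$.*

*Proof.* Let $g_0(y)=Ay$. The function $r\mapsto d_{1/8}(\varphi'_{x,r},g_0)$ is continuous. It tends to $c'|\nabla\varphi'(x)-A|$ as $r\to0$, and to $c'|A|$ as $r\to\infty$.

Fix a small $\delta_0\le\min\{\eta,c'|A|/2\}$, and take $\delta_1$ much smaller. For each $x\in\mathcal E$, choose $r$ at which this function equals $\delta_0$. The mean of $|\nabla\varphi'|$ over $B(x,r)$ is then bounded below. The radii are bounded, so Besicovitch's theorem provides the cover.

If $\pi$ exceeds a fixed small multiple of $\delta_0$, then (I) is trivial. Otherwise apply Proposition 4.3 with $Y_0=0$. By (4.5), $d_{1/8}(g_Y,g_0)\ge\delta_0/2$, so $c''\delta_0\le|Y|\le1$.

If $|\mu|\le|\lambda|/2$, the ball is of type (II). If not, then $|Y(y)|\ge c''\delta_0/6\ge2\delta_1$ on $B_{1/4}$. Hence $|\nabla g_Y-A|\ge2\delta_1$ there, and (4.6) gives (I). ∎

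Fix a continuous function $0\le\mathsf b\le1$, supported in $\{|z-A|<\delta_1\}$, and a radius $\delta_2>0$ such that $\mathsf b(\nabla g)=1$ on $B_{\delta_2}$.

We shall use the following consequence of the weak type inequality. Let $f\ge0$, $0<\delta<\frac12$ and $\mathcal A:=\{M|\nabla\varphi|>c\}$. Then
$$\int_{\mathcal A}\min\{1,Mf\}\,dx\le\delta|\mathcal A|+\int_\delta^1|\{Mf>\sigma\}|\,d\sigma\le C\delta\int|\nabla\varphi|^p+C\log\tfrac1\delta\int f.\tag{6.1}$$

**Proposition 6.2.** *There is $C$, independent of large $k_0$, such that for all $\varphi\in C_c^\infty(\mathbb R^n)$ and $0<\delta<\frac12$,*
$$\int\mathsf b(\nabla\varphi^{k_0})\,dx\le C\log\tfrac1\delta\int\mathcal P(\nabla\varphi)\,dx+C\delta\int|\nabla\varphi|^p\,dx .$$

*Proof.* Apply Lemma 6.1 to the pair of blocks that enters $\mathcal P_{k_0}$. On a ball of type (II) we must have $\int_{B_1}\mathcal P(\nabla\varphi_{x,r})>1$, since otherwise Lemma 5.3 contradicts the smoothness of $\varphi$. So for both types,
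$$|\mathcal E\cap B(x,r/4)|\le C\int_{B(x,r/4)}\min\{1,M(\mathcal P(\nabla\varphi))\}\,dy .$$
Sum over the balls and use (6.1). ∎

Next we attach a starting block to a half-infinite tube. Let $\rho:=\theta/16$, and consider the map with $1+128$ blocks
$$\Psi:=\big(g,\ \rho\,U^+(\cdot/\rho)\big).$$
Let $\tilde P_+$ be associated with $h=\rho^3U^+(\cdot/\rho)$, and put
$$\mathcal Q^+(z',z''):=\tilde P_+(z',\rho^2z'')+\mathcal Q(z'').$$
Then $\mathcal Q^+$ has linear growth and vanishes near the origin, and $\mathcal Q^+(\nabla\Psi)=0$.

**Proposition 6.3.** *For all $\varphi=(\varphi',\varphi'')\in C_c^\infty(\mathbb R^n)$ and $0<\delta<\frac12$,*
$$\int\mathsf b(\nabla\varphi')\,dx\le C\log\tfrac1\delta\int\mathcal Q^+(\nabla\varphi)\,dx+C\delta\int|\nabla\varphi|^p\,dx .$$

*Proof.* Write $f:=\mathcal Q^+(\nabla\varphi)$ and $v:=\varphi''$, and fix a small $\epsilon\le\epsilon_0$. Apply Lemma 6.1 to $(\varphi',\rho^2v)$. Balls of type (I), and balls for which the mean of $f$ over $B(x,r)$ exceeds a fixed small multiple of $\epsilon$, are treated as in Proposition 6.2. Call the remaining balls *sources*. By (6.1), it suffices to show
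$$\sum_{\text{sources}}r^n\le C\int_{\mathcal A}\min\{1,Mf\}\,dx.\tag{6.2}$$

*Step 1. Each source starts a finite chain.* Put $x_0:=x+rY^{-1}(0)$ and $s_0:=\rho r/\lambda$. By (4.5),
$$d_1(v_{x_0,s_0},U^+)\le\epsilon.\tag{6.3}$$
Lemma 5.1 provides a chain starting at $(x_0,s_0)$. It is finite, by (5.1) and the compact support of $v$. Moreover $l\ge1$, because $\pi_0\le\epsilon$.

For $i<l$, let $S_i$ be the set of $y\in B(x_i,|s_i|/4)$ such that
$$\frac1{|B_\sigma|}\int_{B(y,\sigma)}\Big|\xi(\nabla v^i)(y')-\frac{y'-x_i}{s_i}\Big|\,dy'\le\epsilon^{1/4}\qquad\text{for all }\sigma\le|s_i|/2 .$$
By Lemma 5.1(d) and the weak type inequality, $S_i$ fills at least three quarters of that ball.

After decreasing $c$, (5.1) gives $S_i\subset\mathcal A$. On $S_i$ we also have $Mf\ge c(\pi_i+\pi_{i+1})$. Since $\sum_{i\le l}\pi_i>\epsilon$, it follows that
$$r^n\le C\sum_{i<l}\int_{S_i}\min\{1,Mf\}\,dy .$$
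So (6.2) follows once we show that the sets $S_i$, taken over all chains, have bounded overlap.

*Step 2. Chains do not merge.* Consider two charts $(x_i,s_i)$ and $(\bar x_j,\bar s_j)$ for the same block, with $|\bar s_j|\le|s_i|$, whose sets $S_i$ and $\bar S_j$ share a point $y$. Comparing the two affine functions on $B(y,|\bar s_j|/2)$ gives
$$\Big|\frac{\bar s_j}{s_i}-1\Big|+\frac{|\bar x_j-x_i|}{|s_i|}\le C\epsilon^{1/4}.\tag{6.4}$$
This cannot happen for two different charts of one chain.

Suppose both charts have predecessors. By Lemma 5.1(c), the predecessors satisfy (6.4) with a larger constant. Their sets therefore intersect, so they satisfy (6.4) with the original constant. We may thus step back until one of the two charts is the first of its chain.

Assume the other still has a predecessor. In the coordinates of (6.3), this is a chart for block $127$, with small defect, centre close to $-e_n/8$ and scale close to $1$. But block $127$ of $U^+$ vanishes on $B_1$, which contradicts (6.3).

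Hence both charts are first charts. The two sources then have comparable radii and lie within a bounded multiple of these radii from each other. By the bounded overlap of the cover, only boundedly many sources are related in this way to a given one. ∎

## 7. Proof of Theorems 2.1 and 2.2

### 7.1. Proof of Theorem 2.1(b)

*Step 1. The construction.* Take $Q=P$ if $p\ge2$, and $Q=\tilde P^{\rm qc}$ otherwise. In both cases $\kappa\le p$. Choose $\beta$ with
$$\frac p{n-1}<\beta<\frac qn .$$
This is where we use $q>\frac{np}{n-1}$. For a rapidly increasing sequence $\Lambda_j$, put $\varepsilon_j:=\Lambda_j^{-\beta}$. Then
$$\Lambda_j^p\varepsilon_j^{n-1}\to0,\qquad\Lambda_j^q\varepsilon_j^n\to\infty .$$

Fix a dense sequence in $(0,1)^{n-1}$. Inductively, let $a_j$ be its first element outside the closed discs $D_i:=\overline B(a_i,6\varepsilon_i)$, $i<j$. Choose $\Lambda_j$ so large that the discs are disjoint, lie in $(0,1)^{n-1}$ and have total measure at most $\varepsilon$, and that
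$$\Lambda_j^p\varepsilon_j^{n-1}\Big(1+\sum_{i<j}\Lambda_i^q\Big)\le2^{-j}.\tag{7.1}$$
Put $E:=\big((0,1)^{n-1}\setminus\bigcup_jD_j\big)\times(0,1)$. The union of the discs is dense, so every point of $E$ is a limit of points on the axes $\{a_j\}\times\mathbb R$, with $j\to\infty$.

Let $\mathcal Q_j$ be the mollification of $\mathcal Q$ at scale $\Lambda_j^{-q}$. Define
$$F(z):=\langle z\rangle^p+\sum_j\Lambda_j^q\mathcal Q_j(z/\Lambda_j),\qquad u_0(x):=\sum_j\Lambda_j\varepsilon_j\,U\Big(\frac{x-(a_j,0)}{\varepsilon_j}\Big).$$
The $j$-th term of $F$ vanishes for $|z|\le c\Lambda_j$ and is at most $C\Lambda_j^{q-\kappa}|z|^\kappa$. So (H1)–(H3) hold, and $F$ is polyconvex if $p\ge2$.

*Step 2. Existence of minimizers.* On the $j$-th tube, the $j$-th term of $F(\nabla u_0)$ is bounded, because $\mathcal Q(\nabla U)=0$. The later terms vanish there. Thus
$$F(\nabla u_0)\le C\Lambda_j^p\Big(1+\sum_{i<j}\Lambda_i^q\Big)\quad\text{on the $j$-th tube}.$$
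By (7.1), $u_0$ and its smooth partial sums have uniformly bounded energy, so $\mathscr F_{\rm loc}[u_0]<\infty$. By (Q3), $\mathscr F$ is weakly lower semicontinuous, and hence $\mathscr F\le\mathscr F_{\rm loc}$. Both functionals are coercive and lower semicontinuous, so both have minimizers.

*Step 3. Singularities.* Let $v\in u_0+W_0^{1,p}(\Omega)$ have $\mathscr F[v]<\infty$, and extend it by $u_0$. Put $w:=\Lambda_j^{-1}v_{(a_j,0),\varepsilon_j}$, and let $Z$ be the cylinder of radius $6$ about $\mathbb Re_n$. On the part of $Z$ that corresponds to the complement of $\Omega$, we have $w=U$. Since $\mathcal Q\le\mathcal Q_j$,
$$\int_Z\mathcal Q(\nabla w)\,dy\le\frac{\mathscr F[v;\Omega]}{\Lambda_j^q\varepsilon_j^n}\longrightarrow0 .$$

The chart $(-16e_n,1)$ for $w^0$ has defect zero. For large $j$, the chain from Lemma 5.1 is therefore infinite, and it runs along the whole axis. By (5.1), $|\nabla v|\ge c\Lambda_j$ on a set of positive measure within distance $C\varepsilon_j$ of every point of $\{a_j\}\times(0,1)$. Hence $v$ is not Lipschitz near any point of $E$. ∎

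### 7.2. Proof of Theorem 2.2

By scaling and translation, the choice of the ball $\Omega$ is immaterial.

Ad (a). Use the cascade with $Q=\tilde P$ and $t=p$. With $C$ from Proposition 6.2 and $\delta=k_0^{-2}$, put
$$f_0(z):=C\log\tfrac1\delta\,\mathcal P(z)-\mathsf b(z^{k_0})+C\delta|z|^p.\tag{7.2}$$
Then $f_0\ge-1$. Proposition 6.2 and (Q1) give $f_0^{\rm qc}(0)=0$. On the other hand, by Lemma 5.2,
$$\int_{B_6}f_0(\nabla u_*)\,dx\le\frac{C\log k_0}{k_0}-\tfrac12|B_{\delta_2}|<0\tag{7.3}$$
for large $k_0$. Let
$$F_1:=\langle\cdot\rangle^p+T\big((f_0^{\rm qc})_\sigma+1\big).$$
By (Q2) and (5.2), $F_1$ satisfies (H2), (H3) and (2.1). If $\sigma$ is small and $T$ is large, (7.3) and (Q2) give $\int_{B_6}F_1(\nabla u_*)<F_1(0)|B_6|$.

Ad (b). Use the cascade with $t=p$, taking $Q=P$ if $p>2$ and $Q=\tilde P^{\rm qc}$ otherwise. Put $F_2:=\langle\cdot\rangle^p+\mathcal P_\sigma$, where $\mathcal P_\sigma$ is the mollification of $\mathcal P$. The stated properties of $F_2$ follow from (Q2), (Q3) and (5.2).

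Let $\Omega=B_\epsilon$, with $\epsilon$ small and fixed, and let $k_0$ be large. Near $\partial\Omega$, $u_*$ equals the quadratic polynomial $u_0:=(x,x\otimes x)\,\mathbf e_{k_0}$. For small $\sigma$, Lemma 5.2 shows that $\mathscr F[u_*;\Omega]\le Ck_0$. So the minimum exists and is at most $Ck_0$.

Now let $v\in u_0+W_0^{1,p}(\Omega)$ satisfy $\mathscr F[v;\Omega]\le k_0^2/2$, and extend it by $u_*$ to $B_1$. Then $\int_{B_1}\mathcal P(\nabla v)\le k_0^2$, so $\pi_{k_0}\le k_0^{2-D_0}$. Since $Q\ge(|z|-R)_+$,
$$d_{1/8}(v^{k_0},g)\le\|\nabla v^{k_0}-\nabla g\|_{L^1(B_\epsilon)}\le C\epsilon^n+\pi_{k_0}.$$
Proposition 4.3 applies and gives $|Y-\mathrm{id}|\le C\epsilon^n$. By Lemma 5.3, there is a point of $B_{\epsilon/2}$ near which $v\notin W^{1,s}$ for any $s>p$. So the infimum in (b) is at least $k_0^2/2>Ck_0$. ∎

### 7.3. Proof of Theorem 2.1(a)

The idea is to stop the cascade at a high level and to offset the resulting cost by starting a tube that runs out of the domain.

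*Step 1. The integrand.* Choose $t$ with $\frac{np}{n-1}<t<q$. Use the cascade with this exponent and $Q=\tilde P$, and define $f_0$ by (7.2). Let $\gamma_j\ge-1$ be $f_0$ with the term $\mathcal P_j$ omitted. Fix $k_0$ large. As in (7.3), Lemma 5.2 gives $c_3>0$ and $C_4$ such that, for all $j>k_0$,
$$\int_{B_6}\gamma_j(\nabla u_*^{(j)})\,dx\le-c_3,\qquad f_0(\nabla u_*^{(j)})\le\gamma_j(\nabla u_*^{(j)})+w_j\mathbf 1_{B_{6r_j}},\tag{7.4}$$
where $w_j:=C_4j^{D_0}r_j^{-n}$. For large $j$ we have $w_j\log\Lambda_j\le\Lambda_j^q$.

We add the $129$ blocks of Proposition 6.3, with gradient variable $\zeta=(\zeta',\zeta'')$. For a sparse infinite set $J$ of large indices, put
$$f(z,\zeta):=\max\Big\{-1,\ f_0(z)+\sum_{j\in J}w_j\Big[C\log(\Lambda_j^q)\,\mathcal Q^+\Big(\frac\zeta{\Lambda_j}\Big)-\mathsf b\Big(\frac{\zeta'}{\Lambda_j}\Big)\Big]\Big\}+|\zeta|^p,$$
with $C$ from that proposition. The $j$-th bracket vanishes for $|\zeta|\le c\Lambda_j$. So $f$ is continuous and $-1\le f\le L(1+|z|^q+|\zeta|^q)$.

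Apply Proposition 6.2 to the first blocks of a test map. For each $j\in J$, apply Proposition 6.3 with $\delta=\Lambda_j^{-q}$ to the added blocks divided by $\Lambda_j$. The error terms sum to at most $C\sum_{j\in J}\Lambda_j^{-p}\int|\zeta|^p\le\int|\zeta|^p$. Hence $\int f(\nabla\varphi)\ge0$ for all $\varphi\in C_c^\infty$, and
$$f^{\rm qc}(0)=0 .$$

*Step 2. The sequence.* For $j\in J$ let $\varepsilon_j:=6r_j/\delta_2$, and put
$$V_j:=\big(u_*^{(j)},\ \Lambda_j\varepsilon_j\Psi(\cdot/\varepsilon_j)\big).$$
The second part is supported in a cylinder of radius $6\varepsilon_j$ about $\mathbb Re_n$.

Divide $\Omega$ into $l^n$ equal cubes. In each, choose a ball of radius $\frac1{4l}$ with centre $y_i$, so that the centres have distinct projections along $e_n$. Put
$$v_{l,j}(x):=\sum_i\frac1{24l}V_j\big(24l(x-y_i)\big).$$
This map is smooth. For fixed $l$ and large $j$ the cylinders are disjoint, and their union $Z_{l,j}$ within $\Omega$ has measure at most $C_lr_j^{n-1}$.

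Outside $Z_{l,j}$ we have $f=f_0$. Inside, the terms of index $i\in J$ behave as follows.

- For $i=j$, the function $\mathcal Q^+$ vanishes. Also $\mathsf b=1$ on the rescaled balls $B_{6r_j}$, which cancels the term $w_j$ in (7.4).
- For $i>j$, the terms vanish.
- For $i<j$, they sum to at most $\Lambda_j^p$ if $J$ is sparse enough, because $\mathcal Q^+$ has linear growth and $p>1$.

Consequently,
$$\int_\Omega f(\nabla v_{l,j})\,dx\le-24^{-n}c_3+C_l\Lambda_j^pr_j^{n-1}.$$
Now $\Lambda_j^pr_j^{n-1}\le\Lambda_j^{p-t(n-1)/n}\to0$, by the choice of $t$. For the same reason, the second part of $v_{l,j}$ tends to zero in $W^{1,p}(\Omega)$ as $j\to\infty$. The first part is bounded in $W^{1,p}$, and its $L^p$-norm is $O(1/l)$, uniformly in $j$.

A diagonal sequence $v_l:=v_{l,j(l)}$ therefore converges weakly to $0$ in $W^{1,p}(\Omega)$, and
$$\limsup_{l\to\infty}\int_\Omega f^{\rm qc}(\nabla v_l)\,dx\le-24^{-n}c_3<0=f^{\rm qc}(0).$$
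For large $T$, the integrand $F:=\langle\cdot\rangle^p+T(f^{\rm qc}+1)$ has the required properties. ∎
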